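# The exact $L^p$ norms of $\lambda I+S$ and of the Hodge projections on differential forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ and $Q$ be the projections onto exact and coexact forms on $\mathbb R^n$, so that $S=P-Q$ is the Beurling–Ahlfors operator. We determine the $L^p$ norm of $\alpha P+\beta Q$ for all real $\alpha,\beta$, all $n\ge2$ and all $1<p<\infty$. It is the largest norm in an explicit one-parameter family of $2\times2$ matrices. For $S$ the value is $p^*-1$. For the Hodge projections, and in particular for the Leray projection, it is Choi's constant. The same formula holds on every complete Riemannian manifold with nonnegative Weitzenböck curvature.

## 1. Introduction

Throughout, $1<p<\infty$, $q=p/(p-1)$ and $p^*=\max\{p,q\}$.

### Previous results

Iwaniec and Martin [13] conjectured that $\|S\|_p=p^*-1$ on $L^p(\mathbb R^n;\Lambda)$. Improving on [4] and [17], Hytönen [12] proved
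$$\|S\|_{L^p(\mathbb R^n;\Lambda^r)}\le\Big(\frac{2r(n-r)}n+1\Big)(p^*-1),\qquad \|S\|_{L^p(\mathbb R^n;\Lambda)}\le\Big(\frac n2+1\Big)(p^*-1).$$
In September 2026, Agazzi et al. [1] proved the planar conjecture. They also announced that their method extends to forms in higher dimensions, with details to appear later. We therefore regard $\|S\|_p=p^*-1$ on $\mathbb R^n$ as the state of the art.

That identity does not determine the norm of $\alpha P+\beta Q$. For $\beta\le\alpha$, let $C_{p,\beta,\alpha}$ be the best $L^p$ constant for transforms of real martingales by predictable sequences with values in $[\beta,\alpha]$. The available bounds are
$$C_{p,\beta,\alpha}\le\|\alpha P+\beta Q\|_p\le\frac{|\alpha+\beta|}2+\frac{|\alpha-\beta|}2(p^*-1).\tag{1.1}$$
The upper bound is the triangle inequality. The lower bound follows from the theorem of Bañuelos and Osękowski [5] on scalar second-order Riesz transforms, by restricting to one component.

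Burkholder (see [8]) showed that $C_{p,-1,1}=p^*-1$. Choi [11] determined $c_p:=C_{p,0,1}$, which satisfies
$$c_p=\frac p2+\frac12\log\frac{1+e^{-2}}2+O(1/p)\qquad(p\to\infty).$$
For the Leray projection, (1.1) leaves the interval $[c_p,p^*/2]$. Its weak-type $(1,1)$ norm was recently found to be $1$ in [18].

On complete, stochastically complete manifolds with nonnegative Weitzenböck curvature, X.-D. Li [14] proved bounds of the form $C_{n,r}(p^*-1)^{3/2}$ for $P$, $Q$ and $S$ on $r$-forms.

### New results

For $0<\theta<1$, let $\ell^p_\theta$ be $\mathbb R^2$ with the norm $(\theta|\varphi_1|^p+(1-\theta)|\varphi_2|^p)^{1/p}$. Let $E=E_\theta$ be the expectation operator, which replaces both coordinates of $\varphi$ by $\theta\varphi_1+(1-\theta)\varphi_2$. Since $pq=p+q$, the operators $I-pE$ and $I-qE$ are inverse to each other. Define
$$A_\theta=(I-pE_\theta)\begin{pmatrix}\alpha&0\\0&\beta\end{pmatrix}(I-qE_\theta),\qquad K_p(\alpha,\beta)=\sup_{0<\theta<1}\|A_\theta\|_{\ell^p_\theta\to\ell^p_\theta}.\tag{1.2}$$

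Let $M$ be a complete Riemannian manifold without boundary, of dimension $n\ge2$. Write the Hodge Laplacian as
$$\Delta=dd^*+d^*d=\nabla^*\nabla+\mathcal W,$$
and let $\mathcal W_r$ be the restriction of the Weitzenböck curvature $\mathcal W$ to $r$-forms. Thus $\mathcal W_1$ is the Ricci curvature, and $\mathcal W=0$ on $\mathbb R^n$.

Let $P$ and $Q$ be the $L^2$-orthogonal projections onto the closures of $dC_c^\infty$ and $d^*C_c^\infty$. Then $H=I-P-Q$ is the projection onto $\ker\Delta$, and $H=0$ on $\mathbb R^n$. Put $S=P-Q$. We write $\|T\|_p$ for the best constant in $\|Tf\|_p\le C\|f\|_p$, $f\in L^2\cap L^p$.

**Theorem 1.** *Let $1\le r\le n-1$ and suppose $\mathcal W_r\ge0$. Let $\alpha,\beta\in\mathbb R$, and let $\gamma$ lie in the closed interval between them. Then, on real or complex $r$-forms,*
$$\|\alpha P+\beta Q+\gamma H\|_p=K_p(\alpha,\beta)\qquad(1<p<\infty).$$
*If $\mathcal W\ge0$ in all degrees, the same equality holds on the full exterior algebra. The supremum in (1.2) is attained.*

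**Corollary 2.** *Under the same hypotheses, and in particular on $\mathbb R^n$:*

(a) $\|S\|_p=p^*-1$.

(b) $\|P\|_p=\|Q\|_p=\|I-P\|_p=c_p$, *and*
$$c_p=\max_{0<\theta<1}\frac1\theta\Big(\theta|1-p\theta|^p+(1-\theta)(p\theta)^p\Big)^{1/p}\Big(\theta|1-q\theta|^q+(1-\theta)(q\theta)^q\Big)^{1/q}.$$

(c) *For $\beta\le\alpha$ we have $K_p(\alpha,\beta)=C_{p,\beta,\alpha}$, so the lower bound in (1.1) is always an equality. This is also the best constant for Hilbert-valued martingales.*

(d) *The upper bound in (1.1) is strict whenever $p\ne2$ and $|\alpha|\ne|\beta|$.*

For example, the $L^4$ norm of the Leray projection is numerically about $1.79$ in every dimension $n\ge2$.

**Corollary 3.** *Let $\mathcal B$ be the classical Beurling transform on $L^p(\mathbb C)$, given by $\mathcal Bw_{\bar z}=w_z$. For every $\lambda\in\mathbb C$,*
$$\|\lambda I+\mathcal B\|_p=K_p(|\lambda|+1,|\lambda|-1).$$

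We do not claim the Euclidean case of Corollary 2(a) as new, although we prove it in full. To our knowledge, the following are new:

- the exact norms for $|\alpha|\ne|\beta|$ and $p\ne2$, even in the plane;
- the sharp results on curved manifolds, including the one for $S$;
- the formula (1.2) for $C_{p,\beta,\alpha}$.

### Method and credit

For $p>2$ and $x,y$ in a real Hilbert space, let
$$U(x,y)=\big(|y|-(p-1)|x|\big)\big(|x|+|y|\big)^{p-1}$$
be Burkholder's function [8].

Section 2 proves $\int U(f,\Sigma f)\le0$ for the involutions $\Sigma=S\pm H$. As in [1], we pass through the Burkholder–Šverák integrand and the integral formula of [2]. We estimate that integrand by an obstacle decomposition of Brezis–Strauss type [7]. Such decompositions are used for weak-type estimates in [16] and [18].

Since $\Sigma^2=I$, the inequality can be applied to $f-\eta\Sigma f$ for any real $\eta$. The main new step, in Section 3, shows that one choice of $\eta$ gives the sharp bound for $\lambda I+\Sigma$. Section 4 proves the matching lower bound by a staircase laminate, in the spirit of [6].

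## 2. Burkholder's functional on forms

In this section we work on a bundle of forms on which $\mathcal W\ge0$. Complex forms are regarded as pairs of real forms. Fix a sign and put $\Sigma=S\pm H$. This is a self-adjoint involution of $L^2$.

**Proposition 4.** *If $p>2$ and $f\in L^2\cap L^p$, then $\Sigma f\in L^p$ and $\int_M U(f,\Sigma f)\le0$.*

We use three standard facts.

- On a complete manifold, $C_c^\infty$ is a core for the self-adjoint operator $\Delta$; see [10].
- The domain $D(\Delta)$ embeds continuously in $W^{2,2}_{\rm loc}$.
- The first and second derivatives of a $W^{2,2}_{\rm loc}$ function vanish almost everywhere on its zero set.

For $\varepsilon>0$ put $L=\Delta+\varepsilon$.

**Lemma 5.** *Every $f\in L^2$ can be written as $f=\mu+Lu$, with $u\in D(\Delta)$ and $\mu\in L^2$, in such a way that, for $\Omega=\{u\ne0\}$,*
$$|\mu|\le1\ \text{ a.e.},\qquad |\mu|=1\ \text{ a.e. on }\Omega,\qquad |\Omega|\le\int_\Omega|f|<\infty.$$

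*Proof.* For $\delta>0$ let
$$j_\delta(v)=\sqrt{|v|^2+\delta^2}-\delta,\qquad b_\delta(v)=\frac v{\sqrt{|v|^2+\delta^2}}.$$
The function $j_\delta$ is convex, and its gradient $b_\delta$ is Lipschitz. We have
$$(Lv,b_\delta(v))_{L^2}\ge0\qquad(v\in D(\Delta)).\tag{2.1}$$
For $v\in C_c^\infty$, this follows from $\mathcal W\ge0$, integration by parts, and
$$\langle\nabla_iv,\nabla_ib_\delta(v)\rangle=\frac{|\nabla_iv|^2}{(|v|^2+\delta^2)^{1/2}}-\frac{\langle v,\nabla_iv\rangle^2}{(|v|^2+\delta^2)^{3/2}}\ge0.$$
It extends to $D(\Delta)$ by density.

Let $u_\delta$ minimize the continuous, convex, coercive functional
$$\tfrac12\|L^{1/2}v\|_2^2+\int j_\delta(v)-(f,v)$$
on $D(L^{1/2})$. The Euler–Lagrange equation gives $u_\delta\in D(\Delta)$ and $Lu_\delta+b_\delta(u_\delta)=f$. By (2.1),
$$\|Lu_\delta\|_2^2+\|b_\delta(u_\delta)\|_2^2\le\|f\|_2^2.$$
Along a sequence $\delta\to0$ we therefore have $b_\delta(u_\delta)\rightharpoonup\mu$ and $u_\delta\rightharpoonup u:=L^{-1}(f-\mu)$ in $L^2$. By Rellich's theorem we may also assume $u_\delta\to u$ almost everywhere.

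It follows that $|\mu|\le1$ and that $\mu=u/|u|$ on $\Omega$. In particular $|\Omega|\le\|\mu\|_2^2<\infty$. Pairing $f=\mu+Lu$ with $b_\delta(u)$ and using (2.1), we obtain
$$\int_\Omega\frac{|u|}{\sqrt{|u|^2+\delta^2}}\le\int_\Omega|f|.$$
Now let $\delta\to0$. ∎

*Proof of Proposition 4.* **Step 1: approximation of $\Sigma$.** Put
$$\Sigma_\varepsilon=(S\Delta\pm\varepsilon)L^{-1}.$$
For $v\in C_c^\infty$ we have $S\Delta v=(dd^*-d^*d)v$ and
$$\|(S\Delta\pm\varepsilon)v\|_2^2=\|\Delta v\|_2^2\pm2\varepsilon\big(\|d^*v\|_2^2-\|dv\|_2^2\big)+\varepsilon^2\|v\|_2^2\le\|Lv\|_2^2.$$
By density, $\Sigma_\varepsilon$ is an $L^2$ contraction, and
$$\Sigma_\varepsilon Lu=(dd^*-d^*d\pm\varepsilon)u\qquad(u\in D(\Delta)).\tag{2.2}$$
The spectral theorem gives $\varepsilon L^{-1}\to H$ strongly as $\varepsilon\to0$. Hence $\Sigma_\varepsilon\to\Sigma$ strongly.

**Step 2: the Burkholder–Šverák integrand.** For $x,y\ge0$ set
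$$\ell(x,y)=\begin{cases}x^2-y^2,&x+y\le1,\\2x-1,&x+y>1.\end{cases}$$
Since $(x^2-y^2)-(2x-1)=(1-x)^2-y^2$, we have $\ell\ge2x-1$ everywhere, and $\ell\ge x^2-y^2$ when $x\le1$.

Decompose $f\in L^2$ by Lemma 5. Almost everywhere outside $\Omega$, the form $u$ and its first two derivatives vanish. By (2.2), $f=\mu$ and $\Sigma_\varepsilon f=\Sigma_\varepsilon\mu$ there. Hence
$$\int_{M\setminus\Omega}\ell(|f|,|\Sigma_\varepsilon f|)\ge\int_{M\setminus\Omega}|\mu|^2-\|\Sigma_\varepsilon\mu\|_2^2\ge-\int_\Omega|\mu|^2=-|\Omega|.$$
On $\Omega$ we have
$$\int_\Omega\ell(|f|,|\Sigma_\varepsilon f|)\ge2\int_\Omega|f|-|\Omega|\ge|\Omega|.$$
Add these inequalities. Since $\ell$ is continuous and $|\ell(x,y)|\le(x+y)^2$, we can let $\varepsilon\to0$ and obtain
$$\int_M\ell(|f|,|\Sigma f|)\ge0\qquad(f\in L^2).\tag{2.3}$$

**Step 3: integration over scales.** Let $f\in L^2\cap L^p$, and put $x=|f|$, $y=|\Sigma f|$, $s=x+y$. Apply (2.3) to $\Sigma f/t$, multiply by $t^2$, and add $\int(x^2-y^2)=0$. This gives
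$$\int_{\{s>t\}}\big(x^2-(y-t)^2\big)\ge0\qquad(t>0).$$
The integrand is at most $s^2$ in absolute value. With $s_R=\min\{s,R\}$, Fubini's theorem yields
$$\int_M\int_0^{s_R}t^{p-3}\big(x^2-(y-t)^2\big)\,dt\ge0.\tag{2.4}$$

Let $c=\min_{z\in\mathbb R}\int_0^1t^{p-3}(z-t)^2dt>0$. Then (2.4) implies
$$c\int s_R^p\le\frac1{p-2}\int x^2s_R^{p-2}.$$
Since $s_R\in L^2\cap L^\infty$, Hölder's inequality bounds $\|s_R\|_p$ independently of $R$. Thus $\Sigma f\in L^p$.

We may now let $R\to\infty$ in (2.4) by dominated convergence. The proposition follows from the identity
$$\int_0^st^{p-3}\big(x^2-(y-t)^2\big)\,dt=\frac{2\big((p-1)x-y\big)s^{p-1}}{p(p-1)(p-2)}.\qquad∎$$

## 3. A sharp pointwise inequality

**Proposition 6.** *Let $p>2$, $\lambda\ge0$ and $(\alpha,\beta)=(\lambda+1,\lambda-1)$. There are $C>0$, $\kappa_0>0$, $\eta\in(-1,1)$ and $\theta\in(0,1)$ such that*
$$C\le\|A_\theta\|_{\ell^p_\theta\to\ell^p_\theta}\tag{3.1}$$
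*and, for all $f,g$ in any real Hilbert space,*
$$|g+\lambda f|^p-C^p|f|^p\le\kappa_0\,U(f-\eta g,\;g-\eta f).\tag{3.2}$$
*For $\lambda=0$ one can take $C=p-1$.*

*Proof.* For $\lambda=0$, take $\eta=0$ and use Burkholder's elementary inequality [8]
$$|g|^p-(p-1)^p|f|^p\le p(1-1/p)^{p-1}U(f,g).$$
Here (3.1) holds because $A_{1/2}(1,-1)=(1-p)(1,1)$. From now on let $\lambda>0$.

Given $\eta\in(-1,1)$, we use variables $X,Y$ defined by
$$f=X+\eta Y,\qquad g=\eta X+Y,\qquad\text{and we put}\quad h=g+\lambda f.\tag{3.3}$$
In Steps 1–3 these quantities are real numbers. Let $f_\eta(t),g_\eta(t),h_\eta(t)$ be their values at
$$(X,Y)=(t,1-|t|),\qquad -1\le t\le1.$$
At this point $U(X,Y)=1-p|t|$.

**Step 1: the choice of $\eta$.** Let $\mathcal N$ be the weakly compact set of probability measures $\nu$ on $[-1,1]$ with
$$\int t\,d\nu=0,\qquad\int|t|\,d\nu=\frac1p.$$
For $\eta\in J:=[-\frac1{p-1},\frac1{p-1}]$ define
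$$C(\eta)^p=\max_{\nu\in\mathcal N}\frac{\int|h_\eta|^p\,d\nu}{\int|f_\eta|^p\,d\nu},\qquad V_\eta=|h_\eta|^p-C(\eta)^p|f_\eta|^p.$$
The function $f_\eta$ vanishes only at $t_\eta=-\eta/(1+|\eta|)$, and $h_\eta(t_\eta)=1-|\eta|>0$. The set $\mathcal N$ contains no point mass, and it contains measures of full support. Hence $C(\eta)$ is finite, positive and continuous on $J$.

Consider the function
$$z\longmapsto\max\Big\{\int V_\eta\,d\nu:\ \nu\text{ a probability measure on }[-1,1],\ \int(t,|t|)\,d\nu=z\Big\}.$$
It is concave on the triangle with vertices $(0,0)$ and $(\pm1,1)$. It vanishes at the interior point $(0,1/p)$. A supporting affine function at that point gives $\kappa,\omega\in\mathbb R$ with
$$V_\eta(t)\le\kappa(1-p|t|)+\omega t\qquad(-1\le t\le1).\tag{3.4}$$

For fixed $\eta$, the pairs $(\kappa,\omega)$ satisfying (3.4) form a convex set. The set of all such triples $(\eta,\kappa,\omega)$ is closed. It is also bounded, as one sees by taking $t=0,\pm1$. Therefore the two sets
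$$J_\pm=\{\eta\in J:\ \text{(3.4) holds for some }(\kappa,\omega)\text{ with }\pm\omega\ge0\}$$
are closed, and they cover $J$.

Taking $t=t_\eta$ in (3.4) gives
$$\kappa\big(1-(p-1)|\eta|\big)-\omega\eta>0.\tag{3.5}$$
So the left endpoint of $J$ lies in $J_+$ and the right endpoint lies in $J_-$. Since $J$ is connected, there is some $\eta\in J_+\cap J_-$. By convexity, (3.4) holds for this $\eta$ with $\omega=0$. Then (3.5) forces
$$\kappa>0,\qquad|\eta|<\frac1{p-1}.$$

Fix these $\eta$ and $\kappa$, put $C=C(\eta)$, and define
$$\Psi=|h|^p-C^p|f|^p-\kappa U(X,Y).$$
This function is even and $p$-homogeneous, so
$$\Psi\le0\quad\text{on }\mathbb R^2.\tag{3.6}$$
Call $t\in[-1,1]$ a *contact point* if $\Psi=0$ at $(X,Y)=(t,1-|t|)$.

Let $\nu\in\mathcal N$ attain the maximum defining $C$. Both sides of (3.4) have $\nu$-integral zero, so $\nu$ is supported on contact points. In particular there is at least one positive and one negative contact point.

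**Step 2: there are exactly two contact points.** For $Y>0$,
$$U_X=-p(p-1)X(|X|+Y)^{p-2},\qquad U_Y=p\big(Y-(p-2)|X|\big)(|X|+Y)^{p-2}.\tag{3.7}$$
Both expressions are $C^1$, so $\Psi$ is $C^2$ on $\{Y>0\}$. Near $Y=0$,
$$-U(\pm1,Y)=p-1+p(p-2)|Y|+o(|Y|).$$
Hence $\Psi$ has no local maximum at $(X,Y)=(\pm1,0)$, and $\pm1$ are not contact points.

For $|t|<1$ let $\sigma=\operatorname{sgn}t$. When $t=0$, both signs $\sigma=\pm1$ are allowed. Put
$$k=|t|-\eta t\ge0,\qquad m=1-\sigma\lambda,\qquad\kappa'=\frac\kappa{1-\eta^2}.$$
For fixed $\sigma$, the number $k$ is a linear parameter on the corresponding half of $(-1,1)$, and
$$f=\eta+\sigma k,\qquad h=1+\lambda\eta-mk,\qquad h+\sigma mf=1+\sigma\eta>0.\tag{3.8}$$

Use $(f,h)$ as linear coordinates on $\mathbb R^2$, so that
$$X=\frac{(1+\lambda\eta)f-\eta h}{1-\eta^2},\qquad Y=\frac{h-(\eta+\lambda)f}{1-\eta^2}.$$
By (3.7), at the points $(X,Y)=(t,1-|t|)$ we have
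$$\tfrac1p\Psi_h=|h|^{p-2}h-\kappa'\big(1-(p-1)k\big),\tag{3.9}$$
$$\tfrac1p\Psi_f=-C^p|f|^{p-2}f+\kappa'\big(\eta+\lambda+(p-1)\sigma mk\big).\tag{3.10}$$

At a contact point, both expressions vanish and the Hessian of $\Psi$ is negative semidefinite. By Euler's identity, the Hessian annihilates $(f,h)$. It is therefore a nonpositive multiple of $(h,-f)\otimes(h,-f)$.

Differentiating (3.9) and (3.10) in $k$ (from the right if $k=0$) amounts to applying the Hessian to $(\sigma,-m)$. By (3.8), $(h,-f)\cdot(\sigma,-m)=\sigma(1+\sigma\eta)$. Thus at each contact point there is $c\ge0$ such that
$$\kappa'-m|h|^{p-2}=c\,\sigma f,\qquad C^p|f|^{p-2}-\kappa'm=c\,h.\tag{3.11}$$

*We claim that $\sigma f>0$ at every contact point.* Suppose instead that $\sigma f\le0$. Then $k\le|\eta|<1/(p-1)$, so the vanishing of (3.9) gives $h>0$.

Suppose first that $\sigma=1$. The first identity in (3.11) gives $\kappa'\le mh^{p-2}$, so $m>0$. Multiplying by $h$ and using (3.9), we find
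$$1+\lambda\eta-mk=h\le m\big(1-(p-1)k\big)\le1-\lambda-mk.$$
This says $\lambda(1+\eta)\le0$, which is false.

Suppose next that $\sigma=-1$. Then $f=\eta-k\ge0$, and the second identity in (3.11) gives $C^pf^{p-2}\ge\kappa'(1+\lambda)$. Take a positive contact point, with parameters $k_+>0$ and $f_+=\eta+k_+>f$. Subtracting the equations $\Psi_f=0$ at the two points gives
$$C^p(f_+^{p-1}-f^{p-1})=\kappa'(p-1)\big((1-\lambda)k_++(1+\lambda)k\big)<\kappa'(p-1)(1+\lambda)(f_+-f).$$
But by convexity the left side is at least
$$(p-1)C^pf^{p-2}(f_+-f)\ge\kappa'(p-1)(1+\lambda)(f_+-f).$$
This contradiction proves the claim. Since both signs are allowed at $t=0$, the claim also shows that $0$ is not a contact point.

Now suppose that two contact points have the same sign $\sigma$. On the segment joining them we have $\sigma f>0$ and
$$\frac{d^2\Psi}{dk^2}=p(p-1)|f|^{p-2}\big(m^2|h/f|^{p-2}-C^p\big).$$
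This is nonpositive at both ends. By (3.8), $h/f$ is strictly monotone on the segment. So the second derivative is strictly negative in the interior. Since $\Psi$ vanishes at both ends, it is positive in the interior, contradicting (3.6).

Thus there are exactly two contact points $t_-<0<t_+$, and
$$\nu=\theta\delta_{t_-}+(1-\theta)\delta_{t_+}\qquad\text{for some }0<\theta<1.$$

**Step 3: proof of (3.1).** Identify $L^p(\nu)$ with $\ell^p_\theta$, and put $u(t)=t-\eta|t|$. Then $f_\eta=\eta+u$ and $g_\eta=1-\sigma u$. The moment conditions give $Eu=-\eta/p$ and $E(\sigma u)=1/p$. Hence
$$f_\eta=(I-pE)u,\qquad g_\eta=(I-pE)(-\sigma u).$$
It follows that
$$h_\eta=(I-pE)\big((\lambda-\sigma)u\big)=A_\theta f_\eta.$$
Since $\|h_\eta\|_{L^p(\nu)}=C\|f_\eta\|_{L^p(\nu)}\ne0$, we obtain (3.1).

**Step 4: passage to Hilbert space.** Let the variables in (3.3) now be vectors. We have
$$X=f-\eta Y,\qquad h=(\eta+\lambda)f+(1-\eta^2)Y.$$
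Fix $|f|$ and $|Y|$. Then $|X|^2$ and $|h|^2$ are affine functions of
$$\tau=\langle f,Y\rangle\in\big[-|f||Y|,\ |f||Y|\big].$$
The function $z\mapsto z^{p/2}$ is convex on $[0,\infty)$. So is $z\mapsto-U(\sqrt z,|Y|)$, because its derivative
$$\tfrac12p(p-1)(\sqrt z+|Y|)^{p-2}$$
is increasing. Therefore $\Psi$ is convex in $\tau$.

At the two endpoints of the interval, $f$ and $Y$ are collinear, so (3.6) applies. Hence $\Psi\le0$ for all vectors. Finally,
$$(1-\eta^2)(X,Y)=(f-\eta g,\ g-\eta f),$$
which gives (3.2) with $\kappa_0=\kappa(1-\eta^2)^{-p}$. ∎

## 4. The lower bound

A *laminate of finite order starting at $0$* is a probability measure on $\mathbb R^{2\times2}$ obtained from $\delta_0$ by finitely many splittings. Each splitting moves mass from a matrix $A$ to two matrices whose difference has rank at most one, keeping the barycentre $A$.

We use the following standard fact [15, Lemma 3.2]. For every such laminate $\pi$, there are uniformly Lipschitz maps $w_j:[0,1]^2\to\mathbb R^2$, vanishing on the boundary, such that $\int W(\nabla w_j)\to\int W\,d\pi$ for every continuous $W$.

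Identify $z\in\mathbb R^2$ with $\operatorname{diag}(z_1,z_2)$. Splittings parallel to a coordinate axis are then admissible. Call a laminate built only from these *diagonal*.

**Lemma 7.** *Let $N\ge0$ and*
$$W_0(z)=|\alpha z_1+\beta z_2|^p-N^p|z_1+z_2|^p.$$
*If $\int W_0\,d\pi\le0$ for every diagonal laminate of finite order starting at $0$, then $N\ge K_p(\alpha,\beta)$.*

*Proof.* Fix $\theta_1=\theta\in(0,1)$, $\theta_2=1-\theta$ and $\varphi\in\mathbb R^2$. Put
$$u=(I-qE)\varphi,\qquad z=-p(\theta_1u_1,\theta_2u_2),\qquad Z^{i}=z+u_ie_i\quad(i=1,2).$$
Then $Z^i_1+Z^i_2=\varphi_i$ and $\alpha Z^i_1+\beta Z^i_2=(A_\theta\varphi)_i$. So it suffices to prove that
$$D:=\theta_1W_0(Z^1)+\theta_2W_0(Z^2)=\|A_\theta\varphi\|_{\ell^p_\theta}^p-N^p\|\varphi\|_{\ell^p_\theta}^p$$
is nonpositive.

First split $0$ into the four points $(\pm z_1,\pm z_2)$, each with mass $1/4$. For small $\delta>0$, apply the following round of two splittings to the mass $1/4$ at $z$.

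1. Split $z$ into $z+u_1e_1$ and $z'=z-\delta\theta_1u_1e_1$, with masses in the ratio $\delta\theta_1:1$.
2. Split $z'$ into $z'+u_2e_2$ and $z'-\delta\theta_2u_2e_2=(1+\delta/p)z$, with masses in the ratio $\delta\theta_2:1$.

Repeat the round, dilated by $1+\delta/p$, at the last point, and continue for $m$ rounds in total. By homogeneity, the resulting laminate $\pi$ satisfies
$$4\int W_0\,d\pi=B+\big(\delta D+o(\delta)\big)\sum_{j=0}^{m-1}\rho^j+\rho^mW_0(z).$$
Here $B$ is the sum of $W_0$ over the other three initial points, the term $o(\delta)$ is independent of $m$, and
$$\rho=\frac{(1+\delta/p)^p}{(1+\delta\theta_1)(1+\delta\theta_2)}=1+O(\delta^2).$$
Take $m=\lfloor\tau/\delta\rfloor$ and let $\delta\to0$. We obtain $B+\tau D+W_0(z)\le0$ for every $\tau>0$. Hence $D\le0$. ∎

**Proposition 8.** *For $1\le r\le n-1$, and with no curvature assumption, the $L^p$ norm $N$ of $\alpha P+\beta Q+\gamma H$ on $r$-forms is at least $K_p(\alpha,\beta)$.*

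*Proof.* Assume $N<\infty$. For smooth compactly supported forms $\phi$ and $\psi$ of degrees $r-1$ and $r+1$,
$$\|\alpha\,d\phi+\beta\,d^*\psi\|_p\le N\|d\phi+d^*\psi\|_p.\tag{4.1}$$
This property is unchanged when the metric is multiplied by a constant, since the resulting factor in $d^*$ can be absorbed into $\psi$. In normal coordinates at a point, the rescaled metrics $g_{ij}(\varepsilon x)$ tend to $\delta_{ij}$ in $C^1_{\rm loc}$. Thus (4.1) also holds on $\mathbb R^n$.

Let $w=(u,v)\in C_c^\infty(\mathbb R^2;\mathbb R^2)$. Let $e=dx_3\wedge\dots\wedge dx_{r+1}$, with $e=1$ if $r=1$. Choose $0\ne\chi\in C_c^\infty(\mathbb R^{n-2})$ and set $\chi_R=\chi(x_3/R,\dots,x_n/R)$, with $\chi_R=1$ if $n=2$. Take
$$\phi=u\chi_R\,e,\qquad\psi=v\chi_R\,dx_1\wedge dx_2\wedge e.$$
Up to errors $O(1/R)$ on a set of measure $O(R^{n-2})$,
$$d\phi=\chi_R(\partial_1u\,dx_1+\partial_2u\,dx_2)\wedge e,\qquad d^*\psi=\chi_R(\partial_2v\,dx_1-\partial_1v\,dx_2)\wedge e.$$
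Divide the $p$th power of (4.1) by $R^{n-2}$ and let $R\to\infty$. This gives $\int_{\mathbb R^2}W(\nabla w)\le0$, where
$$W(A)=|\alpha a+\beta b|^p-N^p|a+b|^p,\qquad a=(A_{11},A_{12}),\quad b=(A_{22},-A_{21}).$$
By mollification, the same holds for compactly supported Lipschitz maps $w$. Hence $\int W\,d\pi\le0$ for every laminate of finite order starting at $0$. Since $W=W_0$ on diagonal matrices, Lemma 7 applies. ∎

## 5. Proofs of the main results

### Proof of Theorem 1

Write $T=\alpha P+\beta Q+\gamma H$. Proposition 8 gives $\|T\|_p\ge K_p(\alpha,\beta)$ on real $r$-forms. The same bound follows for complex forms and for the full exterior algebra. It remains to prove the upper bound and the attainment of the supremum.

The case $\alpha=\beta$ is trivial. If $p=2$, then $I-2E$ is an isometry, so $\|A_\theta\|=\max\{|\alpha|,|\beta|\}\ge\|T\|_2$ for every $\theta$.

The operator $T$ is self-adjoint. Taking the adjoint of $A_\theta$ with respect to the $\ell^2_\theta$ pairing interchanges $p$ and $q$. By duality we may therefore assume $p>2$.

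By convexity of the norm, we may assume $\gamma\in\{\alpha,\beta\}$. Then
$$T=\pm\frac{|\alpha-\beta|}2(\lambda I+\Sigma'),\qquad\lambda=\frac{|\alpha+\beta|}{|\alpha-\beta|},$$
where $\Sigma'$ or $-\Sigma'$ equals $S\pm H$. Proposition 4 applies to $\Sigma'$, since $U$ depends only on the lengths of its arguments. Also, $K_p$ is symmetric in $(\alpha,\beta)$ and absolutely homogeneous, so
$$K_p(\alpha,\beta)=\frac{|\alpha-\beta|}2K_p(\lambda+1,\lambda-1).$$

Take $C,\kappa_0,\eta,\theta$ from Proposition 6. For $f\in L^2\cap L^p$, put $g=\Sigma'f$ and $F=f-\eta g$. Then $F\in L^2\cap L^p$ and $\Sigma'F=g-\eta f$. Propositions 6 and 4 give
$$\|(\lambda I+\Sigma')f\|_p^p-C^p\|f\|_p^p\le\kappa_0\int_MU(F,\Sigma'F)\le0.$$
Consequently, with $A_\theta$ as in Proposition 6,
$$K_p(\lambda+1,\lambda-1)\le\|\lambda I+\Sigma'\|_p\le C\le\|A_\theta\|\le K_p(\lambda+1,\lambda-1).\tag{5.1}$$
All these quantities are equal, which proves the theorem. ∎

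### Proof of Corollary 2

**(a)** For $p>2$, (5.1) with $\lambda=0$ gives $K_p(1,-1)=p-1$. The case $p<2$ follows by duality, and $K_2(1,-1)=1$.

**(c)** A diagonal laminate of finite order is the terminal law of a finite martingale $(z_1,z_2)$ that starts at $0$ and moves parallel to a prescribed axis at each step. Then $\alpha z_1+\beta z_2$ is a transform of $z_1+z_2$ by a sequence with values in $\{\alpha,\beta\}$. Lemma 7 therefore gives $C_{p,\beta,\alpha}\ge K_p(\alpha,\beta)$.

For the upper bound we may again assume $p>2$ and $(\alpha,\beta)=(\lambda+1,\lambda-1)$ with $\lambda\ge0$. We use Burkholder's theorem [8]: if $X,Y$ are Hilbert-valued $L^p$ martingales whose differences satisfy $|dY_j|\le|dX_j|$ for all $j\ge0$, including the initial values, then $\mathbb E\,U(X_j,Y_j)\le0$.

Let $f=\sum d_j$ be a finite sum of Hilbert-valued martingale differences, and let $g=\sum v_jd_j$ with predictable $v_j\in[-1,1]$. The martingales $f-\eta g$ and $g-\eta f$ have differences $(1-\eta v_j)d_j$ and $(v_j-\eta)d_j$. Moreover,
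$$(1-\eta v_j)^2-(v_j-\eta)^2=(1-\eta^2)(1-v_j^2)\ge0.$$
Taking expectations in (3.2) and using (5.1) gives $\|g+\lambda f\|_p\le K_p(\lambda+1,\lambda-1)\|f\|_p$.

**(b)** By Theorem 1 and (c), all three norms equal $K_p(1,0)=c_p$. For $(\alpha,\beta)=(1,0)$, the matrix $A_\theta$ has rank one:
$$A_\theta\varphi=\theta^{-1}\big\langle\varphi,\ (1-q\theta,-q\theta)\big\rangle_{\ell^2_\theta}\ (1-p\theta,-p\theta).$$
Its norm is the product displayed in the corollary.

**(d)** Normalize to $(\alpha,\beta)=(\lambda+1,\lambda-1)$ with $\lambda>0$. Choose $\theta$ and a unit vector $\varphi$ attaining $K_p(\alpha,\beta)$. Write $A_\theta=\lambda I+A^0$, where $A^0$ corresponds to $(1,-1)$. By (a), $\|A^0\|\le p^*-1$.

If $\|A_\theta\varphi\|=\lambda+p^*-1$, strict convexity of $\ell^p_\theta$ forces $A^0\varphi=(p^*-1)\varphi$. But $A^0$ is similar to $\operatorname{diag}(1,-1)$, whereas $p^*-1>1$. ∎

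### Proof of Corollary 3

Conjugating $\mathcal B$ by rotations multiplies it by arbitrary unimodular constants, so we may assume $\lambda\ge0$. Let $N=\|\lambda I+\mathcal B\|_p$.

For the lower bound, take $w=u-iv$ with $u,v$ real, smooth and compactly supported. Then
$$\int|\lambda w_{\bar z}+w_z|^p-N^p|w_{\bar z}|^p\le0.$$
Where $\nabla(u,v)=\operatorname{diag}(z_1,z_2)$, we have $2w_{\bar z}=z_1+z_2$ and $2w_z=z_1-z_2$. So the integrand equals $2^{-p}W_0$ on diagonal matrices, with $(\alpha,\beta)=(\lambda+1,\lambda-1)$. As in Proposition 8, Lemma 7 gives $N\ge K_p(\lambda+1,\lambda-1)$.

The upper bound is trivial for $p=2$. A Fourier multiplier has the same norm on $L^p$ and $L^q$, so we may assume $p>2$. Apply Proposition 4 on $\mathbb R^2$ to the form $du+d^*(v\,dx_1\wedge dx_2)$. This form has length $2|w_{\bar z}|$, and its image under $S$ has length $2|w_z|$. We recover the inequality of [1]:
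$$\int U(w_{\bar z},w_z)\le0\qquad(w\in C_c^\infty(\mathbb C)).$$
Apply it to the function $w((1-\eta)x_1,(1+\eta)x_2)$ and change variables. This gives
$$\int U(w_{\bar z}-\eta w_z,\ w_z-\eta w_{\bar z})\le0.$$
By (3.2) and (5.1),
$$\|\lambda w_{\bar z}+w_z\|_p\le K_p(\lambda+1,\lambda-1)\|w_{\bar z}\|_p.$$
The functions $w_{\bar z}$ are dense in $L^p(\mathbb C)$, which completes the proof. ∎

## References

For background, see also the survey [3] and Burkholder's original paper [9].

1. A. Agazzi, K. Astala, R. Bañuelos, et al., *Sharp Higher Integrability Theory, Part I: The $L^p$-norm of the Beurling–Ahlfors transform*, arXiv:2609.28311 (2026).
2. A. Baernstein II and S. J. Montgomery-Smith, *Some conjectures about integral means of $\partial f$ and $\bar\partial f$*, arXiv:math/9709215.
3. R. Bañuelos, *The foundational inequalities of D. L. Burkholder and some of their ramifications*, arXiv:1012.4850.
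4. R. Bañuelos and A. Lindeman II, *A martingale study of the Beurling–Ahlfors transform in $\mathbb R^n$*, J. Funct. Anal. 145 (1997), 224–265.
5. R. Bañuelos and A. Osękowski, *Martingales and sharp bounds for Fourier multipliers*, Ann. Acad. Sci. Fenn. Math. 37 (2012), 251–263.
6. N. Boros, L. Székelyhidi Jr. and A. Volberg, *Laminates meet Burkholder functions*, J. Math. Pures Appl. 100 (2013), 687–700.
7. H. Brezis and W. A. Strauss, *Semi-linear second-order elliptic equations in $L^1$*, J. Math. Soc. Japan 25 (1973), 565–590.
8. D. L. Burkholder, *Sharp inequalities for martingales and stochastic integrals*, Astérisque 157–158 (1988), 75–94.
9. D. L. Burkholder, *Boundary value problems and sharp inequalities for martingale transforms*, Ann. Probab. 12 (1984), 647–702.
10. P. R. Chernoff, *Essential self-adjointness of powers of generators of hyperbolic equations*, J. Funct. Anal. 12 (1973), 401–414.
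11. K. P. Choi, *A sharp inequality for martingale transforms and the unconditional basis constant of a monotone basis in $L^p(0,1)$*, Trans. Amer. Math. Soc. 330 (1992), 509–529.
12. T. P. Hytönen, *On the norm of the Beurling–Ahlfors operator in several dimensions*, arXiv:0809.3127; Canad. Math. Bull. 54 (2011).
13. T. Iwaniec and G. Martin, *Quasiregular mappings in even dimensions*, Acta Math. 170 (1993), 29–81.
14. X.-D. Li, *On the $L^p$-estimates for Beurling–Ahlfors and Riesz transforms on Riemannian manifolds*, arXiv:1304.1168.
15. S. Müller and V. Šverák, *Convex integration for Lipschitz mappings and counterexamples to regularity*, Ann. of Math. 157 (2003), 715–742.
16. Y. Ouyang, D. Spector and C. B. Stockdale, *A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\mathbb R^n$*, arXiv:2608.18068 (2026).
17. S. Petermichl, L. Slavin and B. D. Wick, *New estimates for the Beurling–Ahlfors operator on differential forms*, J. Operator Theory 65 (2011), 307–324.
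18. *The Brézis–Strauss Decomposition and Its Applications*, preprint, arXiv:2612.06870 (2026).
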